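\documentclass[reqno, 11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\mathrm{e}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Hard cubes in the continuum]{Hard cubes in the continuum: phase separation and non-uniqueness of Gibbs measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that additive mixtures of axis-parallel hard cubes in $\R^d$ undergo a first-order phase transition. Two sidelengths suffice in dimension $d\geq 5$ and three suffice in dimension $d\geq 3$. If the small cubes may overlap one another, two suffice for all $d\geq 2$ and every size ratio. At the transition, the volume fraction of the large cubes jumps from nearly zero to nearly one and two translation-invariant Gibbs measures coexist. The proof uses no expansion or mixing property of the dense phase. It rests on a way of joining two dense configurations at a cost far below the surface tension created by the small cubes.
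\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

\noindent The starting point of this article is the hierarchical mixture of cubes introduced by Jansen \cite{jansen}, whose Gibbs measures were determined by Jansen and Neumann \cite{jansenneumann}. In that model the cubes are tied to nested dyadic grids. The restriction turns a mixture of hard particles of different sizes into a solvable model, but it also removes the attraction that small particles induce between large ones. Accordingly, there is never more than one Gibbs measure, and a phase transition requires infinitely many sizes. Here we lift the restriction: the cubes remain parallel to the axes but may sit anywhere in $\R^d$.

Whether a difference in size alone can make hard particles separate is an old question. The induced attraction, known as depletion, was described by Asakura and Oosawa \cite{ao}. Lebowitz and Rowlinson \cite{lr} found no separation for hard spheres in the Percus--Yevick approximation, while Biben and Hansen \cite{bh} predicted it at large size ratios. Parallel cubes then became a standard test case. Separation was seen in simulations on the lattice \cite{df} and in the continuum \cite{bk}, and it is predicted by density functional theory \cite{cuesta, mrc}. Frenkel and Louis \cite{fl} proved it for a particular lattice mixture that maps onto the Ising model. We know of no published proof for finitely many sizes of one convex body in Euclidean space.

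Our central result, Theorem~\ref{thm:binary}, establishes phase separation for the binary mixture of hard cubes in every dimension $d\geq 5$ and at every sufficiently large size ratio. The pressure is not differentiable, the Gibbs measure is not unique, and the critical activity is determined up to a factor that tends to one. Theorem~\ref{thm:ternary} gives the same conclusion for $d\geq 3$, in particular in $\R^3$, when a trace of a third size is added. Theorem~\ref{thm:ao} covers the Asakura--Oosawa version of the model for all $d\geq 2$. We do not settle the binary hard mixture in dimensions $2$, $3$ and $4$.

Rigorous phase transitions in the continuum are scarce. Ruelle's theorem on the Widom--Rowlinson model \cite{ruelle} and its extension \cite{gh} use a symmetry between the species, and the plates of \cite{dgj} order at low volume fraction because of their shape. Results without symmetry concern Kac potentials \cite{lmp, hjlp}, saturated interactions \cite{drc} or specially constructed pair potentials \cite{openai}. For hard discs, non-uniqueness has been proved in the hyperbolic plane \cite{bmp}. Hard particles near close packing are better understood on lattices, see for instance \cite{hp, he}.

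The difficulty in our model is the dense phase. It is nearly close-packed, it has elastic modes, and its rows can slide. No convergent expansion for it is known, so Pirogov--Sinai theory \cite{ps, zahradnik} does not apply in its usual form. We keep that theory's division of contours into small and large ones. In place of the expansion we show that two typical dense configurations can be joined cheaply, by a layer of slightly rotated crystals whose rows stretch like one-dimensional hard-rod gases \cite{tonks}. Together with Finner's form of H\"older's inequality \cite{finner}, this determines the partition function of a domain of arbitrary shape up to a small multiple of its surface. Nothing more about the dense phase is needed.

Section~\ref{sec:results} defines the model, states the theorems and explains the role of the dimension. Section~\ref{sec:proofs} contains the proofs.

\section{Main results} \label{sec:results}

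\subsection{Phase separation of hard cubes}

The cube with centre $x\in\R^d$ and side $a$ is $x+[-a/2,a/2)^d$. A mixture is given by a finite set of sides $a$ with activities $z_a>0$. Its partition function in a bounded domain $\Lambda$ is
\[
	\Xi_\Lambda=\sum_{(n_a)}\ \prod_a\frac{z_a^{n_a}}{n_a!}\int_{\Lambda^{\sum_a n_a}}\1_{\{\text{the cubes are disjoint}\}}\,\dd x,
\]
where the integral is over the centres. The \emph{pressure} is $P=\lim|\Lambda|^{-1}\log\Xi_\Lambda$, taken along growing cubes. As in \cite{jansenneumann}, a \emph{Gibbs measure} is a solution of the GNZ equation
\[
	\E\Bigl[\sum_{s\in\omega}f(s,\omega\setminus\{s\})\Bigr]=\sum_a z_a\int\E\bigl[\1_{\{s_{x,a}\text{ meets no cube of }\omega\}}\,f(s_{x,a},\omega)\bigr]\dd x
\]
for measurable $f\geq0$, where $s_{x,a}$ has centre $x$ and side $a$.

The largest side is always $1$ and the smallest is called $\varepsilon$. We write $z=z_\varepsilon$, and we let $p$ be the pressure of the small cubes alone. In the range of activities considered below, $z/2\leq p\leq z$. The pressure $P$ is convex in $\log z_1$. Its left and right derivatives $\phi_-(z_1)\leq\phi_+(z_1)$ with respect to $\log z_1$ are volume fractions of unit cubes.

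\begin{definition} \label{def:separate}
	Let $\eta\in(0,1/2)$ and fix all activities except $z_1$. The mixture \emph{separates with accuracy $\eta$} if there is an activity $z_c$ with
	\[
		|\log z_c-p-d\log p|\leq p^{-0.499},\qquad \phi_-(z_c)\leq\eta,\qquad\phi_+(z_c)\geq1-\eta,
	\]
	and if at $z_1=z_c$ there are two translation-invariant Gibbs measures in which the unit cubes have volume fractions $\phi_-(z_c)$ and $\phi_+(z_c)$.
\end{definition}

\begin{theorem} \label{thm:binary}
	Let $d\geq5$ and $\eta\in(0,1/2)$. There is a $\varrho_0>0$ such that the mixture of hard cubes with sides $1$ and $\varepsilon<1$ separates with accuracy $\eta$ whenever
	\[
		\varepsilon^{-4.98}\leq z\leq\varrho_0\,\varepsilon^{-d}.
	\]
\end{theorem}

\noindent For every sufficiently small $\varepsilon$ this is a non-trivial interval of activities. In particular, a mixture of two of the dyadic sizes of \cite{jansenneumann} can have several Gibbs measures once the grids are removed.

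The two phases differ in the density of small cubes as well. By the GNZ equation, that density is at most $\eta z$ in the dense phase and at least $(1-2^d\eta-2^d\varrho_0)z$ in the dilute one.

\begin{theorem} \label{thm:ternary}
	Let $d\geq3$ and $\eta\in(0,1/2)$. For $\varepsilon<1$ put $M=\lceil\varepsilon^{-1.1}\rceil$ and $b=M/(M+1)$. There is a $\varrho_0>0$ such that the mixture of hard cubes with sides $1$, $b$ and $\varepsilon$ separates with accuracy $\eta$ whenever
	\[
		\varepsilon^{-2.95}\leq z\leq\varrho_0\,\varepsilon^{-d}\quad\text{and}\quad z_b=\exp\bigl(pb^d-p^{1/4}\bigr).
	\]
\end{theorem}

\subsection{Penetrable small cubes}

In the Asakura--Oosawa model, the cubes of side $\varepsilon$ may overlap one another, while all overlaps that involve a unit cube remain forbidden. The definitions above are modified accordingly, and $p=z$.

\begin{theorem} \label{thm:ao}
	Let $d\geq2$ and $\eta\in(0,1/2)$. There is a $z_0<\infty$ such that, for every $\varepsilon\in(0,1)$, the Asakura--Oosawa model of parallel cubes separates with accuracy $\eta$ whenever $z\geq\max\{z_0,\varepsilon^{-4.98}\}$.
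\end{theorem}

\noindent The exponents in the three theorems are not optimised. We make no claim about long-range order in the dense phase.

\subsection{The role of the dimension}

The following picture is only a guide to the proofs. An exposed face of a unit cube keeps the centres of small cubes out of a layer of thickness $\varepsilon/2$. This creates a surface tension of order $K=p\varepsilon$. As long as hard small cubes are dilute, $K$ is at most of order $p^{1-1/d}$.

Now place two dense configurations face to face. Their distance is not an integer, and it varies along the seam. The excess length can be spread over the thermal gaps of long rows of cubes, provided that bundles of rows may slip past each other. We carry this out at a cost of order $p^{0.79}$ per unit area, and we do not expect such a construction to beat $p^{3/4}$. Comparing with $K$ gives the condition $d\geq5$. In Theorem~\ref{thm:ternary}, layers of cubes of side $b$ absorb the excess length instead, which is cheaper.

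\section{Proofs} \label{sec:proofs}

\noindent We prove the three theorems together. Subsection~\ref{subsec:solvent} replaces the small cubes by an effective energy. Subsections~\ref{subsec:gaps} and~\ref{subsec:blocks} bound the entropy of the remaining cubes and show that a typical large block is either almost empty or almost full and regular. Subsection~\ref{subsec:slab} constructs the joining layer. Subsection~\ref{subsec:shapes} deduces the bound for arbitrary shapes, and Subsection~\ref{subsec:end} concludes with a contour argument.

\emph{Case I} refers to Theorems~\ref{thm:binary} and~\ref{thm:ao}, and \emph{Case II} to Theorem~\ref{thm:ternary}. Put $\varrho=z\varepsilon^d$ for hard small cubes and $\varrho=0$ for penetrable ones. We fix a number $\zeta\in(0,\eta/7]$ that is sufficiently small in terms of $d$. Constants $C,c>0$ depend on $d$ only. The symbol $o(1)$ denotes a quantity that tends to zero as $p\to\infty$ and $\varrho\to0$ at fixed $\zeta$, uniformly in everything else. Distances are taken in the maximum norm.

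The hypotheses allow us to take $p$ large and $\varrho$ small. They give $\varepsilon\geq p^{-0.201}$ in Case~I, and $p^{-0.34}\leq\varepsilon=o(1)$ in Case~II. Set
\[
	\delta=\frac1p,\qquad K=p\varepsilon,\qquad L=\lceil Kp^{0.499}\rceil,\qquad A=KL^{d-1},\qquad\kappa=\frac A{L^d}\sim p^{-0.499}.
\]
A \emph{block} is a set $Lx+[0,L)^d$ with $x\in\Z^d$, so $A$ is the order of the surface energy of a block. Distances between blocks refer to the indices $x$, and blocks at distance one are neighbours. A \emph{triple} is the union of a block and its neighbours. We write $\#V$ for the number of blocks in $V$. We also need the lengths
\begin{align*}
	\text{Case I:}&\qquad M_0=\lceil p^{0.54}\rceil,\quad M_1=\lceil p^{0.14}\rceil M_0,\quad w=\lceil p^{1.22}\rceil,\\
	\text{Case II:}&\qquad M_0=M_1=p^{0.375}\geq M,\quad w=2M,
\end{align*}
and the tolerances $r_k=M_k\,p^{-0.746}$ for $k=0,1$. In both cases
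\[
	r_0=o(\varepsilon),\qquad r_1=o(1),\qquad M_1+w=o(L).
\]

\subsection{Integrating out the small cubes} \label{subsec:solvent}

Cubes of side $1$ or $b$ are called \emph{large}. From now on a configuration $\omega$ is a set of disjoint large cubes, and $\omega_V$ consists of those with centre in $V$. A point is \emph{covered} if it lies in a unit cube and \emph{void} if it lies in no large cube. Let $D(q)$ be the distance from $q$ to the union of the large cubes, and put
\[
	Z=\{0<D<\varepsilon/2\},\qquad Z_1=\{\varepsilon/4<D<\varepsilon/2\},\qquad U=\{D\geq\varepsilon/2\}.
\]
The centres of small cubes must lie in $U$. We will often use that $Z$ has volume at most $C\varepsilon$ within any cube of side one.

\begin{lemma} \label{lem:mayer}
	The partition function of small cubes with centres in a bounded set $U$ equals $\exp\int_U(p+\psi(q,U))\,\dd q$. Here $\psi$ is defined for all measurable sets, is translation covariant, vanishes for $U=\R^d$, and satisfies
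	\[
		|\psi(q,U)-\psi(q,U')|\leq C\varrho p\,\e^{-\dist(q,U\triangle U')/\varepsilon}.
	\]
\end{lemma}

\begin{proof}
	For penetrable cubes take $\psi=0$. Otherwise use the Mayer series with Ursell functions $\varphi_n$ and set
	\[
		\psi(q,U)=\sum_{n\geq2}\frac{z^n}{n!}\int\bigl(\1_{U^{n-1}}(x)-1\bigr)\varphi_n(q,x)\,\dd x.
	\]
	The tree-graph inequality \cite{penrose} gives $\int|\varphi_n(q,x)|\dd x\leq n^{n-2}(2\varepsilon)^{d(n-1)}$, so the $n$-th term is at most $z(2^d\e\varrho)^{n-1}$ in absolute value. Moreover, $\varphi_n(q,x)$ vanishes unless all points lie within $(n-1)\varepsilon$ of $q$.
\end{proof}

\noindent A \emph{region} is a finite union of axis-parallel boxes whose boundary, within any cube of side one, lies in at most $C$ hyperplanes. We let $\area(V)$ be the number of cubes of the unit grid that meet this boundary, and we put $V^\circ=\{q:\dist(q,V^c)>1\}$. Define
\[
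	h(q,\omega)=p\,\1_Z(q)-\1_U(q)\,\psi(q,U),\qquad H_V(\omega)=\int_{V^\circ}h(q,\omega_V)\,\dd q.
\]
Let $\pi_V$ be the unnormalised grand-canonical measure on configurations with centres in $V$, with activity $p^d\exp(\mu/L^d)$ for unit cubes and, in Case~II, activity $\exp(-p^{1/4})$ for cubes of side $b$. Put $m_V=\e^{-H_V}\pi_V$. Since the large cubes, $Z$ and $U$ partition space up to a null set, Lemma~\ref{lem:mayer} gives
\begin{equation} \label{eq:F}
	P=p+\frac{F(\mu)}{L^d}\ \text{ at }\ z_1=p^d\e^{p+\mu/L^d},\qquad F(\mu)=\lim_{\Lambda}\frac{\log m_\Lambda(1)}{\#\Lambda}.
\end{equation}
The letter $\Lambda$ always denotes a large cube made of blocks. A block contains at most $L^d$ centres of unit cubes. Hence $F$ is convex with slopes in $[0,1]$, and $\mu$ changes weights by a factor of at most $\e^{|\mu|}$ per block. We take $\mu=0$ until the end of Subsection~\ref{subsec:slab}. All bounds with an error $o(A)$ per block remain valid for $\mu=o(A)$.

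\begin{lemma} \label{lem:local}
	For every region $V$ and every configuration $\omega$,
	\begin{gather}
		\int_{V\cap U}|\psi(q,U)|\,\dd q\leq C\varrho\bigl(p|Z_1\cap V|+K\area(V)\bigr),\label{eq:psi}\\
		\Bigl|H_V(\omega)-\int_{V^\circ}h(q,\omega)\,\dd q\Bigr|\leq C\varrho K\area(V).\label{eq:loc}
	\end{gather}
	If $V$ is the disjoint union of regions $V_k$, then
	\begin{equation} \label{eq:sub}
		m_V\leq\exp\Bigl(C\varrho K\sum_k\area(V_k)\Bigr)\bigotimes_km_{V_k}.
	\end{equation}
\end{lemma}

\begin{proof}
	For $q\in U$ choose $q'$ with $D(q')=\varepsilon/2$ and $|q-q'|=\dist(q,U^c)$. At least a fraction $2^{-d}$ of the points within $\varepsilon/4$ of $q'$ belong to $Z_1$. Therefore
	\[
		|\psi(q,U)|\leq C\varrho p\,\varepsilon^{-d}\int_{Z_1}\e^{-|q-y|/\varepsilon}\,\dd y,
	\]
	and integration over $q$ gives \eqref{eq:psi}. Cubes with centre outside $V$ change $Z$ and $U$ only outside $V^\circ$, so \eqref{eq:loc} follows from Lemma~\ref{lem:mayer}. For \eqref{eq:sub}, drop the exclusion between different $V_k$ and use \eqref{eq:loc}. By \eqref{eq:psi}, the negative part of $h$ has integral at most $C\varrho K\area(V_k)$ over $V_k\setminus V_k^\circ$.
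\end{proof}

\subsection{Comparison with independent gaps} \label{subsec:gaps}

In this subsection $V$ is a region inside a triple with $\area(V)\leq CL^{d-1}$, and all cubes have their centres in $V$. Let $N_b$ be the number of cubes of side $b$, and put $Z^\circ=Z\cap V^\circ$ and $Q=\lceil\sqrt p\,\rceil$. Note that $1/Q\leq\varepsilon/4$.

\subsubsection*{Gaps and channels}
Round all centres down to $Q^{-1}\Z^d$. A unit cube is \emph{inner} if its rounded centre has distance at least $3$ from $V^c$. Fix an inner cube $s$ and a direction $i$, and let projections be along $e_i$. Let $F_i(s)$ be the projection of the rounded cube $s$ with a margin of width $3/Q$ removed. A large cube is a \emph{reference} for $(s,i)$ if its rounded $i$-th coordinate is smaller than that of $s$ and its rounded projection comes within $1/Q$ of $F_i(s)$. The true projections of $s$ and of a reference overlap, so the reference lies entirely below $s$ in direction $i$.

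Let $g_i(s)\geq0$ be the distance in direction $i$ from $s$ to its nearest reference. If there is no reference, measure the distance to the lower face of the cube of side $10L$ concentric with the triple. Put $\gamma_i(s)=\min\{g_i(s),1/Q\}$. The \emph{channel} $R_i(s)$ is the open box with cross-section $F_i(s)$ and thickness $\gamma_i(s)$ that lies directly below $s$.

Channels are void, because a cube meeting $R_i(s)$ would be a closer reference. They are also disjoint. This is clear for equal directions. If $q\in R_i(s)\cap R_j(s')$ with $i\neq j$, then $s\neq s'$ and both cubes contain $q+\frac3{2Q}(e_i+e_j)$, which is impossible. All channels lie in $Z^\circ\setminus Z_1$. We call the rest of $Z^\circ$ the \emph{excess set} and denote its volume by $E$. Then $|Z_1\cap V^\circ|\leq E$, and \eqref{eq:psi} gives
\begin{equation} \label{eq:Hlower}
	H_V\geq p\sum_{s,i}|R_i(s)|+\tfrac12pE-o(A).
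\end{equation}

\subsubsection*{Frames}
For a covered point $q$, let $X_i(q)\in(0,1]$ be the distance from $q$ to the upper face, in direction $i$, of the cube that contains it. Put $X_i(q)=0$ at other points.

Given an offset $u\in[0,1)^d$, every unit cube contains exactly one \emph{site} of the lattice $u+\Z^d$. A site is \emph{occupied} if it is covered and \emph{vacant} otherwise. Two occupied sites $v-e_i$ and $v$ form a \emph{link}. Its \emph{gap} $a=X_i(v)-X_i(v-e_i)\geq0$ is the distance between the two cubes. If the cube $s$ at $v$ is inner and no cube of side $b$ lies within distance $2$ of $v$, the \emph{error} of the link is
\[
	\bigl|\min\{a,\varepsilon/2\}-\gamma_i(s)\bigr|.
\]
An occupied site is \emph{grazing} if one of the numbers $X_i(v)$ lies within $\delta\log p$ of $0$ or $1$. Finally, put $Z_2=\{q\in Z^\circ:D(q)>\delta\log p\}$.

\begin{lemma} \label{lem:frame}
	Every configuration has an offset with the following properties.
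	\begin{itemize}
		\item[(a)] The number of nearest-neighbour pairs of an occupied and a vacant site is at most $C(|Z^\circ|+E/\varepsilon+N_b+L^{d-1})$.
		\item[(b)] The sum of $\min\{Qa,1\}$ over all links is at most $C(Q|Z^\circ|+N_b+L^{d-1})$.
		\item[(c)] The sum of all errors is at most $C(E+|Z^\circ|/Q)$.
		\item[(d)] At most $CL^d\delta\log p$ sites are grazing.
		\item[(e)] The total area of $Z_2$ in the two-dimensional coordinate planes through the sites is at most $C|Z_2|$.
	\end{itemize}
\end{lemma}

\begin{proof}
	By Markov's inequality it suffices to prove each bound on average over $u$. For (d) and (e) this is immediate. Cubes that are not inner, or that are close to a cube of side $b$, contribute at most $C(N_b+L^{d-1})$ to (a) and (b). For any other unit cube $s$ and a point $y$ of its lower face, let $\lambda(y)$ be the length of the void segment that starts at $y$ in direction $-e_i$. For fixed $i$ these segments are disjoint. The site $v$ in $s$ is uniformly distributed. Given its projection $y$, the site $v-e_i$ is vacant with probability $\min\{\lambda,1\}$, and otherwise the gap of the link is $\lambda$.

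	The initial part of the segment, of length $\min\{\lambda,1\}$, either lies in $Z^\circ$ or spends a length of at least $\varepsilon/4$ in $Z_1$. This proves (a), since each run of occupied sites has as many upper ends as lower ends. The initial part of length $\min\{\lambda,1/Q\}$ lies in $Z^\circ$, which proves (b).

	For (c) we must integrate $(1-\lambda)_+|\min\{\lambda,\varepsilon/2\}-\gamma_i(s)|$ over $y$ and sum over $s$. If the segment meets a channel of another direction, it crosses that channel completely, so $\lambda\geq1-6/Q$. Such segments contribute at most $C|Z^\circ|/Q$. On the other segments, the integrand is at most the length spent in the excess set if $y\in F_i(s)$, and at most that length plus $\gamma_i(s)$ if not. The part of the face outside $F_i(s)$ has measure at most $C/Q$, and (c) follows.
\end{proof}

\noindent We fix one such offset for each configuration and index the sites by $\Z^d$. The \emph{type} of the configuration is the set of occupied indices together with the rounded centres of the corresponding cubes.

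Fix a type, the cubes of side $b$ and the unit cubes that are not inner. This determines all references. The map from the centres of the inner cubes to the numbers $g_i(s)$ is then triangular when the cubes are ordered by their rounded $i$-th coordinate. It is injective and preserves volume, so we may use the $g_i(s)$ as coordinates.

\begin{lemma} \label{lem:master}
	There is a $p'=p(1+O(p^{-1/2}\log p))$ such that, for all $f\geq0$,
	\[
		m_V(f)\leq\e^{o(A)}\sup\mathbf E\Bigl[f\exp\bigl(-\tfrac14pE-\tfrac12p^{1/4}N_b\bigr)\Bigr].
	\]
	The supremum is over the data just fixed. Under $\mathbf E$ the $g_i(s)$ are independent with density proportional to $\exp(-p'\min\{g,1/Q\})$ on $[0,10L]$, and the integrand is zero if they do not come from a configuration with these data. In particular, $m_V(1)\leq\e^{o(A)}$.
\end{lemma}

\begin{proof}
	We count the types that occur for given $N_b$ and $k=\lceil|Z^\circ|\rceil$. The occupied set is determined by the ends of its runs. Along a run in direction $i$, the rounded $i$-th coordinate minus the index is non-decreasing. On a stretch of links with gaps below $1/Q$ it changes at most $1+Q\sum a$ times. By Lemma~\ref{lem:frame}(a) and~(b), a type is therefore described by at most $C(Qk+N_b+L^{d-1})$ entries, each with at most $p^C$ possible values.

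	Now sum over $k$, $N_b$ and the types, and integrate over the cubes that were fixed. All this is bounded by a supremum if we insert the factor
	\[
		\exp\bigl(C(Q|Z^\circ|+Q+N_b+L^{d-1})\log p\bigr).
	\]
	Here $|Z^\circ|=E+(1-6/Q)^{d-1}\sum\gamma_i(s)$ and $(Q+L^{d-1})\log p=o(A)$. By \eqref{eq:Hlower}, each $g_i(s)$ is left with the weight $p\exp(-p'\gamma_i(s))$, which has integral $1+O(p^{-1/2}\log p)$. The normalising factors contribute $\exp(CL^dp^{-1/2}\log p)=\e^{o(A)}$.
\end{proof}

\subsection{Typical blocks} \label{subsec:blocks}

The \emph{shore} of a configuration is the set of uncovered points within distance $5$ of a large cube. The following labels of a block $B$ are computed from $\omega_B$ alone.

\begin{definition} \label{def:labels}
	The block $B$ is \emph{dilute} if it contains at most $\zeta L^d$ centres of large cubes. It is \emph{dense} if the following conditions hold.
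	\begin{itemize}
		\item[(i)] The uncovered part of $B$ has volume at most $\zeta L^d$.
		\item[(ii)] The shore has volume at most $\zeta\varepsilon L^d$.
		\item[(iii)] For $k\in\{0,1\}$, every $i$, and every $t\in\R^d$ with $t_i=0$ and $|t|\leq M_k$, the covered points $q\in B$ with $|X_i(q+t)-X_i(q)|>r_k$ have volume at most $\zeta L^d$.
	\end{itemize}
	A triple is \emph{bad} unless its blocks are all dilute or all dense.
\end{definition}

\begin{prop} \label{prop:bad}
	There is a $c_0=c_0(d)>0$ such that every triple $V$ satisfies
	\[
		m_V(V\text{ is bad})\leq\e^{-\tau},\qquad\tau=c_0\zeta^{1-1/d}A.
	\]
\end{prop}

\noindent The main work concerns Condition~(iii). Neighbouring rows fluctuate like independent random walks, so they are usually offset against each other. Exclusion forces these offsets to have a common sign, which makes their sum persist along the rows. An offset between two columns then opens a hole at each row it crosses, and there is little room for such holes.

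\begin{proof}
	Put
	\[
		\ell=\lceil p^{0.68}\rceil,\qquad n=\lceil p^{0.183}\rceil,\qquad\sigma=\delta p^{0.249},\qquad\Delta=\delta p^{0.431}.
	\]
	Then $\Delta=o(n\sigma)$ and $n\sigma=o(\varepsilon)$. In this proof, ``almost all'' sites means all but $o(L^d)$ of them. Lattice lines are cut into segments of a given length at the multiples of that length.

	\emph{Step 1: three likely events.} We claim that the following hold with $\mathbf E$-probability at least $1-\e^{-2A}$. Only segments occupied throughout by inner cubes are considered, and the direction $i$ is that of the segment.
	\begin{itemize}
		\item[(E1)] The sum of those $\gamma_i(s)$ that exceed $\delta\log p$ is at most $C\delta A$.
		\item[(E2)] On all but $o(L^d/\ell)$ segments of length $\ell$, the partial sums of $\gamma_i-\delta$ stay in $[-\Delta,\Delta]$.
		\item[(E3)] Let $t\in\{n,\lceil p^{0.498}\rceil\}$ and $k=\lceil\log p\rceil$. A \emph{window} consists of $k$ consecutive segments of length $t$ on each of two neighbouring parallel lines. Let $S$ be the difference of the partial sums of $\gamma_i$ on the two lines. For all but $o(L^d/(kt))$ windows, no interval of length $4\delta\sqrt t$ is visited by $S$ during more than $k^{7/8}$ segments.
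	\end{itemize}
	Since $\mathbf E\exp(\frac14p\gamma\1_{\{\gamma>\delta\log p\}})\leq1+p^{-1/2}$, (E1) follows from the exponential Markov inequality.

	The mean of $\gamma$ is $\delta(1+O(p^{-1/2}\log p))$. By Bernstein's maximal inequality, a segment violates the bound in (E2) with probability at most $\exp(-cp^{0.182})$. Segments are independent and $A=o(p^{0.182}L^d/\ell)$, so a union bound over sets of segments gives (E2).

	For (E3), the range of $S$ on one segment has mean length at most $C\delta\sqrt t$. Take two segments separated by $j\geq1$ others, and apply the Berry--Esseen theorem to the increment between them. Their ranges come within $4\delta\sqrt t$ of each other with probability at most $Cj^{-1/2}$. The expected number of close pairs is thus at most $Ck^{3/2}$, and a window fails with probability at most $Ck^{-1/4}$. The windows split into boundedly many independent families, and $A=o(k^{-5/4}L^d/t)$. Chernoff's bound gives (E3).

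	By Lemma~\ref{lem:master}, outside a set of $m_V$-measure $\e^{-A}$ we have (E1)--(E3) as well as $E\leq C\delta A$ and $N_b\leq Cp^{-1/4}A$. We assume all this from now on.

	\emph{Step 2: consequences in the frame.} By (E1),
	\[
		|Z^\circ|\leq CL^d\delta\log p,\qquad|Z_2|\leq C\kappa\delta L^d.
	\]
	By Lemma~\ref{lem:frame}(c), the errors sum to at most $C\kappa\delta L^d$. Call an occupied site \emph{defective} if it is within distance $3$ of a vacant site, a grazing site, a link with gap above $\varepsilon/2$, a cube of side $b$ or a cube that is not inner. By Lemma~\ref{lem:frame} there are at most $\nu L^d$ defective sites, where $\nu=C\delta\log p$ in Case~I and $\nu=Cp^{-0.749}$ in Case~II. In both cases
	\begin{equation} \label{eq:nu}
		\ell\nu=o(1),\qquad M_1\bigl(n\nu+p^{-0.748}\bigr)=o(1).
	\end{equation}
	A set of sites is \emph{sound} if all of them are occupied and none is defective. From (E1) and the bound on the errors,
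	\begin{equation} \label{eq:biggaps}
		\sum_{\text{sound links}}(a-\delta\log p)_+\leq C\kappa\delta L^d.
	\end{equation}

	\emph{Step 3: holes.} Fix two directions, say $1$ and $2$, and consider a lattice plane parallel to them. Its sites are $(i,j)$, with rows of constant $j$ and columns of constant $i$. Write $X_{ij}$ and $Y_{ij}$ for the values of $X_1$ and $X_2$, and put
	\[
		\alpha_{ij}=X_{i,j+1}-X_{ij},\qquad\beta_{ij}=Y_{ij}-Y_{i+1,j}.
	\]
	Consider a plaquette with four sound corners. Its two diagonal pairs of cubes are disjoint, which means
	\begin{equation} \label{eq:diag}
		\begin{gathered}
			X_{i+1,j+1}\geq X_{ij}\ \text{ or }\ Y_{i+1,j+1}\geq Y_{ij},\\
			X_{i+1,j}\geq X_{i,j+1}\ \text{ or }\ Y_{i,j+1}\geq Y_{i+1,j}.
		\end{gathered}
	\end{equation}
	Let $G_{ij}$ be $2\delta\log p$ plus twice the sum of the gaps of its four links. We claim that the area of $Z_2$ in the plaquette is at least
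	\begin{equation} \label{eq:hole}
		\bigl(\min\{|\alpha_{ij}|,\varepsilon/2\}-G_{ij}\bigr)_+\bigl(|\beta_{ij}|-G_{ij}\bigr)_+.
	\end{equation}
	Suppose that $\alpha_{ij}>G_{ij}$ and $|\beta_{ij}|>G_{ij}$. The second line of \eqref{eq:diag} forces $\beta_{ij}>0$. In coordinates centred at the site $(i,j)$, the rectangle
	\[
		(X_{i+1,j},X_{i,j+1})\times(Y_{i+1,j+1},Y_{ij})
	\]
	is void. Keep its points with first coordinate below $X_{ij}+\varepsilon/2$ and remove a margin of width $\delta\log p$. What remains lies in $Z_2$, because no nearby site is grazing. This gives \eqref{eq:hole}. The case $\alpha_{ij}<-G_{ij}$ is its mirror image.

	\emph{Step 4: row offsets persist.} Cut each plane into \emph{strips} of $n$ rows and $\ell+1$ columns, where consecutive strips share their end columns. Almost all occupied sites $(i,j)$ have the following three properties.
	\begin{itemize}
		\item[(1)] Row $j$ of the strip is sound, and $X_{i'j}-\delta i'$ varies by at most $3\Delta$ along it.
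		\item[(2)] $|\alpha_{ij}|>\sigma$.
		\item[(3)] Columns $i$ and $i+1$ of the strip are sound, all links among their sites have gap at most $2\delta\log p$, and $|\beta_{ij'}|>\delta\sqrt n$ in every row $j'$ of the strip.
	\end{itemize}
	Indeed, by \eqref{eq:nu} the segments and windows through almost all occupied sites are sound. By Markov's inequality, their errors almost always sum to at most $\Delta/2$ on a row and to at most $\delta$ on a window. Then (1) follows from (E2). The lower bounds in (2) and (3) follow from (E3), since on such a window $\alpha$ or $\beta$ equals $\pm S$ plus a constant, up to an error $\delta$. The bound on the gaps follows from \eqref{eq:biggaps} and $n\kappa=o(1)$.

	Call a strip \emph{good} if it has a column $i_0$ in which at least $95\%$ of the sites satisfy (1)--(3). Property (3) forces the whole column to be occupied, so almost all occupied sites lie in good strips.

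	In column $i_0$, the numbers $\beta_{i_0j}$ have one sign and exceed the gaps in absolute value. By \eqref{eq:diag}, either $\alpha_{i_0j}\geq-2\delta\log p$ for all $j$ or $\alpha_{i_0j}\leq2\delta\log p$ for all $j$. Choose rows $j_1$ and $j_2$ with property (1) in the first and last tenth of the strip. By (2), $|X_{i_0j_2}-X_{i_0j_1}|\geq0.6\,n\sigma$. By (1), $|X_{ij_2}-X_{ij_1}|\geq n\sigma/2$ for \emph{every} $i$. Hence every sound column of a good strip satisfies
	\begin{equation} \label{eq:spread}
		\sum_j\min\{|\alpha_{ij}|,\varepsilon/2\}\geq n\sigma/2.
	\end{equation}

	\emph{Step 5: column offsets are small.} In a good strip put $G_i=\sum_jG_{ij}$. Call column $i$ \emph{exceptional} if columns $i$ and $i+1$ are not both sound, or if $G_i>n\sigma/4$. By \eqref{eq:biggaps}, exceptional columns contain at most $C(n\nu+\kappa\delta/\sigma)L^d$ sites in total, and $\kappa\delta/\sigma\leq p^{-0.748}$.

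	In any other column, $\beta_{ij}$ varies by at most $G_i$. By \eqref{eq:hole} and \eqref{eq:spread}, the area of $Z_2$ between columns $i$ and $i+1$ is at least
	\[
		\frac{n\sigma}4\Bigl(\max_j|\beta_{ij}|-2G_i\Bigr).
	\]
	Sum over these columns, in all good strips of all parallel planes, and use Lemma~\ref{lem:frame}(e). The result is
	\[
		\sum|\beta_{ij}|\leq C\bigl(\kappa\delta/\sigma+n\delta\log p\bigr)L^d\leq Cp^{-0.748}L^d.
	\]
	Let $m$ be an integer with $|m|\leq2M_k$. By \eqref{eq:nu} and Markov's inequality, almost all occupied sites $v$ are such that $v+me_1$ is occupied and $|X_2(v+me_1)-X_2(v)|\leq M_kp^{-0.747}$. The same holds for any two distinct directions.

	Now fix $i$ and $t$ as in Definition~\ref{def:labels}(iii). Change one coordinate at a time, using \eqref{eq:biggaps} for steps in direction $i$. We find that almost all occupied $v$ satisfy
	\begin{equation} \label{eq:smooth}
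		v+t'\text{ is occupied and }|X_i(v+t')-X_i(v)|\leq r_k
	\end{equation}
	for all $t'\in\Z^d$ with $|t'-t|\leq2$. The number of exceptions is $o(L^d)$ uniformly in $t$.

	\emph{Step 6: the labels.} By the coarea formula, there is an $r\in(\varepsilon/4,\varepsilon/2)$ for which the set $\{D\leq r\}$ has perimeter at most $4E/\varepsilon\leq CL^{d-1}$ in $V^\circ$. Apply the relative isoperimetric inequality in a cube of side $20$ around each large cube. This shows that the shore has volume at most $|Z^\circ|+N_b+CL^{d-1}=o(\varepsilon L^d)$, which gives (ii).

	Let $q$ lie in the cube of a site $v$ that satisfies \eqref{eq:smooth}. Then $q+t$ lies in the shore or in the cube of one of the sites $v+t'$. In the second case, $X_i(q+t)-X_i(q)$ is congruent modulo $1$ to $X_i(v+t')-X_i(v)$. The two are equal unless $X_i(q)$ is within $r_k$ of $0$ or $1$. This gives (iii). In both conditions, passing from $\omega_V$ to $\omega_B$ affects only a negligible boundary layer.

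	Finally, Lemma~\ref{lem:master} shows that $pE\leq8\tau$ outside a set of measure $\e^{-2\tau+o(A)}$. The perimeter above is then at most $32c_0\zeta^{1-1/d}L^{d-1}$. If $c_0$ is small, the relative isoperimetric inequality in $V^\circ$ shows that $\{D\leq r\}$ or its complement has volume at most $\zeta L^d/4$ in $V^\circ$. In the first case all blocks of $V$ are dilute. In the second case they satisfy (i) and are all dense.
\end{proof}

\subsection{Filling a slab} \label{subsec:slab}

We next construct configurations that nearly attain the bound of Lemma~\ref{lem:master}. Rotating the lattice of centres slightly separates diagonal neighbours, as in the Pythagorean tiling of the plane. The rows can then fluctuate independently.

Put $\theta=p^{-3/4}$. Let $\Omega$ be the antisymmetric matrix with $\Omega_{ij}=2^j$ for $i<j$, and let $T=\mathrm{Id}+\theta\Omega$. Fix a large constant $C_0$. A \emph{brick} is an axis-parallel box with sides $n_i(1+\delta_i)+C_0\theta$, where $n_i\in\N$ and $|p\delta_i-1|\leq1/2$. Remove a margin of width $C_0\theta/2$ and divide the rest into $\prod_in_i$ boxes with sides $1+\delta_i$. Their images under $T$ are the \emph{cells} of the brick.

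\begin{lemma} \label{lem:brick}
	Take bricks with disjoint interiors and select $N$ of their cells. Let $N'$ be the total number, over all directions, of maximal runs of consecutive selected cells within a brick. Consider the configurations that have one unit cube for each selected cell, centred within $\theta/3$ of the centre of that cell. If $\mathcal V$ is the void volume in the selected cells, the integral of $p^{dN}\e^{-p\mathcal V}$ over these configurations is at least
	\[
		\exp\Bigl(-Cp^{-1/2}N-Cp^{1/4}N'-\sum_{\text{selected cells}}\ \sum_i(p\delta_i-1)^2\Bigr).
	\]
\end{lemma}

\begin{proof}
	We first check that only nearest neighbours within one brick can overlap. Before $T$ is applied, the centres of cells in different bricks have distance at least $1+C_0\theta$. So do those in one brick whose indices differ by two or more in some direction. For large $C_0$ such cubes stay disjoint.

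	Suppose next that the indices differ by $k\in\{-1,0,1\}^d$ with at least two non-zero entries. The integers $k_i(\Omega k)_i$ sum to zero. For the smallest $i$ with $k_i\neq0$, this integer is a non-empty signed sum of distinct powers of $2$, so it is not zero. Hence $k_i(\Omega k)_i\geq1$ for some $i$. In that direction the centres of the two cubes differ by at least $1+\theta-C\theta\delta-2\theta/3>1$.

	The constraints therefore factorise. Along each run in direction $i$, the $i$-th displacements must lie in $[-\theta/3,\theta/3]$ and have increments at least $-\delta_i$. Take a random walk started uniformly in $[-\theta/6,\theta/6]$ whose steps are centred exponential variables of standard deviation $\delta_i$. Donsker's theorem, applied on time intervals of length $\lceil(p\theta)^2\rceil$, shows that it stays in $[-\theta/3,\theta/3]$ for $m$ steps with probability at least $\exp(-C-Cmp^{-1/2})$. On that event its density is at most $3\theta^{-1}(\e\delta_i)^{-m}\e^{Cp\theta}$. A run of $m+1$ cells thus contributes at least
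	\[
		(\e p\delta_i)^{m+1}\exp\bigl(-Cmp^{-1/2}-Cp^{1/4}\bigr)
	\]
	to the integral of $p^{dN}$. Here $\e p\delta_i\geq\exp(p\delta_i-(p\delta_i-1)^2)$.

	Since $\det T=1+O(\theta^2)$, a cell has volume $1+\sum_i\delta_i+O(\theta^2)$. The cubes protrude from the union of the selected cells by a total volume of at most $C\theta N'$. Hence $\mathcal V\leq\sum_{\text{cells}}\sum_i\delta_i+C\theta^2N+C\theta N'$, and the terms $p\delta_i$ cancel.
\end{proof}

\noindent Up to translations and permutations of the coordinates, a \emph{slab} is the box $\Sigma=[-w,w]\times\Sigma'$ with $\Sigma'=[0,L-4w]^{d-1}$. Let $\Sigma^+$ be its $1$-neighbourhood and put $\Pi_\pm=\{\pm(w+\frac12)\}\times\Sigma'$.

In Case~I, partition $\R^{d-1}$ into cubes $I$ of side $M_0(1+\delta)+C_0\theta$, and group these into cubes $J$ that are $M_1/M_0$ times as wide. In Case~II, use cubes $I=J$ of side $M+p^{-2}$, and replace $T$ by the identity. The prisms $T(\R\times I)$ cut $\Pi_\pm$ into \emph{tiles}. Let $q_I$ and $q_J$ be the points where the axes of the prisms over $I$ and $J\supset I$ meet the hyperplane of $\Pi_\pm$. A point $q$ of the tile of $I$ is an \emph{outlier} if
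\[
	q\text{ is uncovered},\quad|X_1(q)-X_1(q_I)|>r_0\quad\text{or}\quad|X_1(q_I)-X_1(q_J)|>r_1.
\]
For a configuration $\omega$, define
\begin{align*}
	\Theta_\pm(\omega)={}&(\text{area of the outliers in }\Pi_\pm)+\varepsilon^{-1}(\text{area of the shore in }\Pi_\pm)\\
	&+\varepsilon^{-1}(\text{volume of the shore within distance $1$ of }\Pi_\pm).
\end{align*}

\begin{lemma} \label{lem:fill}
	Let $\omega_\pm$ be configurations. Let $\xi$ be a configuration without centres in $\Sigma$ that agrees with $\omega_\pm$ on the centres in $\{w<\pm x_1<w+10\}\times\Sigma'$. Then
	\[
		\int\e^{-p|Z\cap\Sigma^+|-p|Z_1\cap\Sigma^+|}\,\pi_\Sigma(\dd\xi')\geq\exp\bigl(-o(A)-CK\Theta_+(\omega_+)-CK\Theta_-(\omega_-)\bigr).
	\]
	The integral is over the $\xi'$ compatible with $\xi$ that keep distance $5$ from the lateral faces of $\Sigma$, and $Z$ and $Z_1$ refer to $\xi\cup\xi'$.
\end{lemma}

\begin{proof}
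	We use only those $J$ whose prisms cross $\Sigma$ at distance at least $10$ from its lateral faces.

	\emph{Construction in Case I.} We describe the side of $\Pi_+$. The other side is treated in the same way. The cube that covers $q\in\Pi_+$ has its lower face at $x_1=w-\frac12+X_1(q)$. Put $u_J=X_1(q_J)$. Put $u_I=X_1(q_I)$ if this is within $r_1$ of $u_J$, and $u_I=u_J$ otherwise. Let $y_I$ and $y_J$ be the centres of $\{0\}\times I$ and $\{0\}\times J$. With $n_0=\lceil p^{1.08}\rceil$, define
	\begin{align*}
		t_J&=w-\tfrac12+u_J-\theta(\Omega y_J)_1-n_0(1+\delta),\\
		t_I&=w-\tfrac12+u_I-\theta(\Omega y_I)_1-2r_0.
	\end{align*}
	We use a layer of wide bricks $[0,t_J]\times J$ followed by a layer of narrow bricks $[t_J,t_I]\times I$.

	Since $t_J\sim w$, a wide brick can be given $\delta_1=\delta+O(1/w)$ and $\delta_i=\delta+O(\theta/M_0)$ for $i\geq2$. Since $t_I-t_J=n_0(1+\delta)+O(r_1)$, a narrow brick can be given $\delta_1=\delta+O(r_1/n_0)$ and $\delta_i=\delta$ for $i\geq2$. As $\theta M_0=o(r_0)$, the cells of the narrow brick end at
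	\[
		x_1=w-\tfrac12+u_I-(2+o(1))r_0.
	\]
	Select all cells except those whose cube could meet a cube of $\xi$. The omitted cells lie within distance $3$ of $\Pi_+$. Per unit area of $\Sigma'$, the exponent in Lemma~\ref{lem:brick} is bounded in absolute value by a constant times
	\[
		wp^{-1/2}+p^{1/4}\Bigl(\frac w{M_1}+\frac{n_0}{M_0}+1\Bigr)+\frac{p^2}w+\frac{wp^2\theta^2}{M_0^2}+\frac{p^2r_1^2}{n_0}\leq Cp^{0.79}.
	\]
	This is $o(K)$, because $K\geq p^{0.799}$.

	\emph{Construction in Case II.} Over each $I$, the values $X_1(q_I)$ on $\Pi_-$ and $\Pi_+$ give the positions of two faces as above. Shorten the interval between them by $2r_0$ at each end. Its length lies between $3M$ and $5M$. The numbers $k+jb$, with $k\in\N$ and $0\leq j\leq M$, include all multiples of $1/(M+1)$ in this range. So the interval can be filled, up to a length $2/M$, by $k$ layers of $M^{d-1}$ unit cubes and $j$ layers of $(M+1)^{d-1}$ cubes of side $b$, each with a free play of $p^{-4}$ in every direction.

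	The cell of a cube is now the box in which it moves. Omit the cells that meet $\xi$. There are at most $CM$ cubes per unit area, each of weight at least $\exp(-Cp^{1/4})$, and the void in and between the stacks is at most $CMp^{-2}$ per unit area. The cost per unit area is at most $Cp^{0.625}$. This is $o(K)$, because $K\geq p^{0.66}$.

	\emph{The rest of $Z$.} In both cases the selected cells lie within $o(\varepsilon)$ of their cubes, so they do not meet $Z_1$. It remains to show that the part of $Z\cap\Sigma^+$ outside these cells has volume at most $o(\varepsilon L^{d-1})+C\varepsilon(\Theta_++\Theta_-)$.

	The margins of the bricks contribute at most $C\theta(w/M_1+n_0/M_0+1)=o(\varepsilon)$ per unit area. The unused prisms and the lateral faces contribute at most $C\varepsilon(w+M_1)L^{d-2}$, since $Z$ is there confined to the vicinity of the surfaces of $\Sigma$ and of the filling. All other points lie within distance $3$ of $\Pi_\pm$.

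	Mark the points of $\Pi_\pm$ that are within distance $3$ of one of the following: the boundary of a tile, a large cube whose section by $\Pi_\pm$ consists of outliers, or an uncovered point of $\Pi_\pm$ outside the shore. The marked points are covered by $o(L^{d-1})+C\Theta_\pm$ unit patches, and the volume of $Z$ over each patch is at most $C\varepsilon$. Over unmarked points no cell was omitted. A remaining point of $Z$ therefore projects onto the shore, or lies in the shore beyond $\Pi_\pm$, or lies between the filling and the face of a cube whose section contains no outliers. The first two kinds have volume at most $C\varepsilon\Theta_\pm$. The third kind forms a layer of thickness at most $4r_0$ in Case~I and $4r_0+2/M$ in Case~II, which is $o(\varepsilon)$.
\end{proof}

\subsection{Partition functions of arbitrary shapes} \label{subsec:shapes}

We now let $\mu$ vary. By Lemma~\ref{lem:master} and \eqref{eq:sub}, $F(0)\leq o(A)$. The empty configuration gives $F\geq0$. Lemma~\ref{lem:brick}, applied to one large brick with $\delta_i=\delta$, gives $F(\mu)\geq\mu-o(A)$ for $0\leq\mu\leq A$. By convexity, the points
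\[
	\mu_-=\sup\{\mu:F'(\mu+)\leq7\zeta\},\qquad\mu_+=\inf\{\mu:F'(\mu-)\geq1-7\zeta\}
\]
satisfy
\begin{equation} \label{eq:mu}
	\mu_-\leq\mu_+,\qquad\mu_\pm=o(A).
\end{equation}
Our goal is to prove $\mu_-=\mu_+$. All values of $\mu$ below are $o(A)$, and so is $F(\mu)$.

We abbreviate the labels dilute and dense by $-$ and $+$. For a finite union of blocks $V$, let $n_\pm(V)$ be the number of its blocks that do not have the label $\pm$. Let $\partial V$ be the union of its blocks within distance $2$ of the complement.

\begin{lemma} \label{lem:glue}
	Let $V\subset\Lambda$ be a union of blocks at distance at least $10$ from $\Lambda^c$, and put $V'=(\Lambda\setminus V)\cup\partial V$. There is a $C_1=C_1(d)$ such that, for either label,
	\[
		m_\Lambda(1)\geq\e^{-C\zeta A(\#\partial V+\#\partial\Lambda)}\,m_V\bigl(\e^{-C_1An_\pm(\partial V)}\bigr)\,m_{V'}\bigl(\e^{-C_1An_\pm(\partial V)}\bigr).
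	\]
\end{lemma}

\begin{proof}
	Let $W$ be the union of the blocks whose triples lie in $V$, and let $x\in[-L/2,L/2]^d$. The boundary of $W+x$ consists of at most $C\#\partial V$ faces of side $L$. Centre a slab on each face. These slabs are disjoint. Let $\mathsf R$ be their union with the $2$-neighbourhood of the boundary of $W+x$, and put
	\[
		V_1=(W+x)\setminus\mathsf R,\qquad V_2=\Lambda\setminus\bigl((W+x)\cup\mathsf R\bigr).
	\]
	Then $V_1\subset V$ and $V_2\subset V'$, while $V\setminus V_1$, $V'\setminus V_2$ and $\mathsf R$ lie in $\partial V$.

	Take configurations $\omega$ in $V$ and $\omega'$ in $V'$, and keep $\xi=\omega_{V_1}\cup\omega'_{V_2}$. For the label $+$, fill a slab by Lemma~\ref{lem:fill} if all blocks that it can reach as $x$ varies are dense in both $\omega$ and $\omega'$. Leave the rest of $\mathsf R$ empty. For the label $-$, leave all of $\mathsf R$ empty. An empty part costs at most $CK$ for each cube of $\xi$ within distance $3$ of it.

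	By Lemma~\ref{lem:local}, the total weight of these extensions of $\xi$ is at least $\e^{-\Phi_x}$ times the weight of $\xi$ under $m_{V_1}\otimes m_{V_2}$. Here $\Phi_x(\omega,\omega')$ is the sum of the costs just listed, plus $o(A)(\#\partial V+\#\partial\Lambda)$. By \eqref{eq:sub} and Lemma~\ref{lem:master}, integrating out the discarded cubes of $\omega$ and $\omega'$ gives an error of the same order. Including it in $\Phi_x$, we obtain
	\[
		m_\Lambda(1)\geq(m_V\otimes m_{V'})\bigl(\e^{-\Phi_x}\bigr)\quad\text{for every }x.
	\]

	Now average over $x$. The part of $\mathsf R$ outside the slabs costs at most $CKwL^{d-2}=o(A)$ per face. For a filled slab, Definition~\ref{def:labels} shows that $\Theta_\pm$ has mean at most $C\zeta L^{d-1}$. For an empty slab that can reach only dilute blocks, the mean number of nearby cubes obeys the same bound. Any other slab costs at most $CA$. The mean of $\Phi_x$ is therefore at most
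	\[
		C\zeta A(\#\partial V+\#\partial\Lambda)+C_1A\bigl(n_\pm(\partial V,\omega)+n_\pm(\partial V,\omega')\bigr),
	\]
	and Jensen's inequality completes the proof.
\end{proof}

\noindent We will use Finner's inequality \cite{finner} in the following form. Consider a product of finite measure spaces and functions $f_j\geq0$, each depending on a set $S_j$ of coordinates. Suppose that the weights $c_j>0$ satisfy $\sum_{j:S_j\ni i}c_j=1$ for every coordinate $i$. Then $\int\prod_jf_j^{c_j}\leq\prod_j(\int f_j)^{c_j}$, where $f_j$ is integrated over the coordinates in $S_j$ only.

\begin{prop} \label{prop:area}
	Let $\mu=\mu_\pm$. For every finite union of blocks $V$,
	\[
		m_V\bigl(n_\pm(\partial V)=0\bigr)\leq\exp\bigl(F(\mu_\pm)\#V+C\zeta A\,\#\partial V\bigr).
	\]
\end{prop}

\begin{proof}
	By continuity, we may take $\mu$ slightly below $\mu_-$ or slightly above $\mu_+$. Let $\langle\cdot\rangle$ denote expectation under the normalised measure $m_\Lambda$. We first show that
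	\begin{equation} \label{eq:minority}
		\limsup_\Lambda\frac{\langle n_\pm(\Lambda)\rangle}{\#\Lambda}\leq C\zeta.
	\end{equation}
	Partition $\Lambda$ into triples, up to a boundary layer, and let $n$ be the number of bad ones. By \eqref{eq:sub}, Lemma~\ref{lem:master} and Proposition~\ref{prop:bad}, we have $m_\Lambda(\e^{\tau n})\leq\e^{o(A)\#\Lambda}$. Since $m_\Lambda(1)\geq1$, Jensen's inequality shows that the mean fraction of unlabelled blocks is $o(1)$. By convexity, the limit points of the mean density of unit cubes are at most $7\zeta$ for $\mu<\mu_-$ and at least $1-7\zeta$ for $\mu>\mu_+$. This bounds the fraction of blocks with the opposite label and proves \eqref{eq:minority}.

	Next we claim that any finite unions of blocks $W'\subset W$ satisfy
	\begin{equation} \label{eq:lower}
		\log m_W\bigl(\e^{-C_1An_\pm(W')}\bigr)\geq F(\mu)\#W-C\zeta A(\#W'+\#\partial W).
	\end{equation}
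	Apply Finner's inequality to the product of the measures $\pi_B$ over the blocks $B\subset\Lambda$. Use all block translates of $W$ that fit in $\Lambda$, each with weight $1/\#W$ and with the corresponding translate of the function
	\[
		\1_{\{\text{the cubes of }\omega_W\text{ are disjoint}\}}\exp\bigl(-H_W-C_1An_\pm(W')\bigr).
	\]
	Near the boundary of $\Lambda$, complete the weights with the constant function $1$ on single blocks. By Lemma~\ref{lem:local}, $H_W\leq\int_Wh(q,\omega)\,\dd q+o(A)\#\partial W$. Up to a factor of surface order in $\Lambda$, the left side of Finner's inequality is therefore at least
	\[
		m_\Lambda\Bigl(\exp\Bigl(-C_1A\frac{\#W'}{\#W}\,n_\pm(\Lambda)\Bigr)\Bigr)\exp\Bigl(-o(A)\frac{\#\partial W}{\#W}\#\Lambda\Bigr).
	\]
	Use Jensen's inequality and \eqref{eq:minority}, take logarithms and let $\Lambda$ grow. This proves \eqref{eq:lower}.

	Finally, place $k^d$ well separated translates of $V$ periodically in a cube $\Lambda$ whose side is proportional to $k$. Apply Lemma~\ref{lem:glue} to their union. By \eqref{eq:loc}, the first factor splits over the translates up to an error $o(A)\#\partial V$ for each. Bound the second factor by \eqref{eq:lower}. We get
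	\begin{align*}
		\log m_\Lambda(1)\geq{}&k^d\log m_V\bigl(n_\pm(\partial V)=0\bigr)+F(\mu)\bigl(\#\Lambda-k^d\#V\bigr)\\
		&-C\zeta A\bigl(k^d\#\partial V+\#\partial\Lambda\bigr).
	\end{align*}
	Divide by $k^d$ and let $k\to\infty$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:binary}, \ref{thm:ternary} and~\ref{thm:ao}} \label{subsec:end}

The surface error $C\zeta A$ in Proposition~\ref{prop:area} is at most $C\zeta^{1/d}\tau$. For small $\zeta$ it is thus much smaller than the cost of a bad triple.

\begin{prop} \label{prop:jump}
	If $\zeta$ is sufficiently small, then $\mu_-=\mu_+$.
\end{prop}

\begin{proof}
	Suppose that $t=\mu_+-\mu_->0$. Choose $\mu\in[\mu_-,\mu_+]$ such that
	\[
		F(\mu_-)=F(\mu_+)-(\mu_+-\mu)=:F_0.
	\]
	Between $\mu_-$ and $\mu_+$ the slopes of $F$ lie in $[7\zeta,1-7\zeta]$. Hence
	\begin{equation} \label{eq:gap}
		F(\mu)-F_0\geq7\zeta\max\{\mu-\mu_-,\mu_+-\mu\}\geq\tfrac72\zeta t.
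	\end{equation}
	We will show that $F(\mu)-F_0\leq3\zeta t$.

	Call a block of $\Lambda$ bad if its triple is bad or does not fit in $\Lambda$. The \emph{contours} are the connected components of the set of blocks of $\Lambda$ within distance $10$ of a bad block. For $r\in\N_0$, let $\mathcal S_r$ be the union of the contours of diameter at least $r$, and call the other contours small. The \emph{hull} of a small contour $\Gamma$ is its union with the finite components of its complement. Every line in direction $e_1$ through the hull meets $\Gamma$, so the hull has at most $(\diam\Gamma+1)\#\Gamma$ blocks. The number $U_r$ of blocks in the hulls of small contours thus satisfies
	\begin{equation} \label{eq:U}
		U_r\leq\sum_{k<r}\#\mathcal S_k.
	\end{equation}

	Let $V$ be a component of $\Lambda\setminus\mathcal S_r$. Its blocks outside the hulls all have the same label. Indeed, the exterior boundary of a contour is connected \cite{timar} and meets no contour, so a path in $V$ leaves each maximal hull with the label with which it entered. The blocks of $\partial V$ have this label too. They are within distance $2$ of a block of $V$ adjacent to $\mathcal S_r$. Such a block lies in no contour, and it lies in no hull because a small contour cannot surround a large one.

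	If the label of $V$ is $-$, then $V$ contains at most $(\zeta\#V+U)L^d$ unit cubes, where $U$ counts its blocks in hulls. If the label is $+$, it contains at least $((1-\zeta)\#V-U)L^d$ of them. In $V$ we may thus replace $\mu$ by $\mu_-$ or $\mu_+$ and apply Proposition~\ref{prop:area}. In either case, the integral of $\e^{-tU}$ over such configurations in $V$ is at most
	\[
		\exp\bigl((F_0+\zeta t)\#V+C\zeta A\,\#\partial V\bigr).
	\]

	Now fix $\mathcal S_r=\mathcal S$. This set contains at least $c\#\mathcal S-C\#\partial\Lambda$ disjoint bad triples. There are at most $C^{\#\mathcal S}$ choices for these triples and for the labels of the components, and $\sum_V\#\partial V\leq C\#\mathcal S$. Factorise by \eqref{eq:sub}. Use Proposition~\ref{prop:bad} on the bad triples and Lemma~\ref{lem:master} on the other blocks of $\mathcal S$. For small $\zeta$ we obtain, with some $c_1=c_1(d)>0$,
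	\[
		m_\Lambda\bigl(\1_{\{\mathcal S_r=\mathcal S\}}\e^{-tU_r}\bigr)\leq\exp\bigl((F_0+\zeta t)\#\Lambda-3c_1\tau\#\mathcal S+CA\,\#\partial\Lambda\bigr).
	\]
	Every component of $\mathcal S$ has at least $r+1$ blocks, and at most $C^k$ connected sets of $k$ blocks contain a given block. Summing over $\mathcal S$ gives
	\[
		\log m_\Lambda\bigl(\e^{c_1\tau\#\mathcal S_r-tU_r}\bigr)\leq\bigl(F_0+\zeta t+\e^{-c_1\tau(r+1)}\bigr)\#\Lambda+CA\,\#\partial\Lambda.
	\]

	Pass to a sequence of cubes along which $b_r=\lim\langle\#\mathcal S_r\rangle/\#\Lambda$ exists for all $r$, and put $u_r=\sum_{k<r}b_k$. By Jensen's inequality and \eqref{eq:U},
	\begin{equation} \label{eq:key}
		F(\mu)-F_0+c_1\tau b_r\leq t(\zeta+u_r)+\e^{-c_1\tau(r+1)}.
	\end{equation}
	Let $R=\lfloor c_1\tau/(2t)\rfloor$. Drop the non-negative term $F(\mu)-F_0$ and sum over $r<R$. This gives $u_R\leq\frac12(\zeta+u_R)+o(1)$, so $u_R\leq\zeta+o(1)$. Moreover,
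	\[
		\e^{-c_1\tau(R+1)}\leq\frac1{c_1\tau(R+1)}\leq\frac{2t}{(c_1\tau)^2}.
	\]
	Thus \eqref{eq:key} with $r=R$ gives $F(\mu)-F_0\leq(2\zeta+o(1))t$, contradicting \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:binary}, \ref{thm:ternary} and~\ref{thm:ao}]
	Let $\mu_c=\mu_-=\mu_+$ and $z_c=p^d\exp(p+\mu_c/L^d)$. By \eqref{eq:F} and the definition of $\mu_\pm$, we have $\phi_-(z_c)\leq7\zeta\leq\eta$ and $\phi_+(z_c)\geq1-\eta$. By \eqref{eq:mu}, $\mu_c/L^d=o(\kappa)$, which gives the required bound on $\log z_c$.

	The Gibbs measures come from the usual compactness argument. Let $z_1$ be a point at which $P$ is differentiable, and average the finite-volume measures of the full mixture over translations. Their correlation functions are bounded by products of activities, so they have an accumulation point for local convergence. It is translation invariant. It solves the GNZ equation because the interaction has finite range, and by convexity its density of unit cubes is $\partial P/\partial\log z_1$. Now let $z_1\uparrow z_c$ and $z_1\downarrow z_c$ along such points and take accumulation points once more. This gives two translation-invariant Gibbs measures at $z_c$ with volume fractions $\phi_-(z_c)$ and $\phi_+(z_c)$.
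\end{proof}

\end{document}
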